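\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,left=3.4cm,right=3.4cm,top=3.6cm,bottom=3.6cm]{geometry}
\usepackage{enumitem}
\usepackage[linktocpage=true]{hyperref}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\Fi}{\mathrm{F}_\infty}
\newcommand{\FPi}{\mathrm{FP}_\infty}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\HF}{\mathrm{HF}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

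\title[$C^\ast$-simplicity and finiteness properties]{$C^\ast$-simplicity, the amenable radical and finiteness properties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Le Boudec showed that a group with trivial amenable radical need not be $C^\ast$-simple. We construct a finitely presented simple group with this behaviour, and also a group of type $\Fi$. The latter contains every finitely presented group. We further embed every countable group into a group of type $\FPi$ that has trivial amenable radical and is not $C^\ast$-simple. The main tool is that every finitely presented group with solvable word problem is a subnormal subgroup of a group of type $\Fi$.
\end{abstract}

\maketitle

\section{Introduction}

A countable group $G$ is called $C^\ast$-simple when the $C^\ast$-algebra $C^\ast_r(G)$ generated by its left regular representation is simple. Non-abelian free groups have this property \cite{Pow}, and a group with a non-trivial amenable normal subgroup never does \cite{PS}. So a $C^\ast$-simple group has trivial amenable radical. By \cite{BKKO}, this weaker condition holds exactly when $C^\ast_r(G)$ has a unique trace.

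\medskip

Building on \cite{KK,BKKO}, Le Boudec proved that the two conditions are not equivalent \cite{LB}. His examples act on trees, some of them are finitely generated and simple, and every countable group embeds into one of them. Further examples were given in \cite{IO,BIO,Iva}, and the phenomenon was explained in terms of uniformly recurrent subgroups in \cite{Ken,LBMB}. On the other hand, the two conditions agree for linear groups \cite{BKKO} and for groups with rapid decay \cite{BGK}.

\medskip

It is natural to ask whether they also agree under a finiteness assumption. The groups $G(F,F')$ of \cite{LB} acting on locally finite trees are not finitely presented, and we know of no finitely presented example in the literature. Thompson's group $T$ would be one if and only if Thompson's group $F$ were amenable \cite{HO,LBMB}, which is excluded by the recent preprint \cite{BG}. The infinite finitely presented simple group of \cite{OAIam} is not $C^\ast$-simple, but it is its own amenable radical. The purpose of this paper is to show that neither finite presentability nor type $\Fi$ makes the two conditions equivalent.

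\medskip

Higman's embedding theorem was recently extended to higher finiteness properties. Bartholdi and Mikhailov \cite{BM} treated types $\mathrm{F}_n$ and $\mathrm{FP}_n$, and OpenAI \cite{OAI} constructed a group of type $\Fi$ containing all finitely presented groups. The appendix of \cite{BM} combines the two arguments to embed every countable group into a group of type $\FPi$. As in \cite{FFZ}, the groups are ascending HNN-extensions of a universal group, and we shall use the homological criterion from these works. Their results do not apply directly to our problem, because the failure of $C^\ast$-simplicity is not inherited by overgroups: every countable group $\Gamma$ lies in the $C^\ast$-simple group $\Gamma\ast\Z\ast\Z$. It is inherited from \emph{subnormal} subgroups, and most of our work consists in making the embedding subnormal.

\section{Results}

All groups are discrete. A group is of type $\Fi$ if it has a classifying space with finitely many cells in each dimension. It is of type $\FPi$ if the trivial module $\Z$ has a resolution by finitely generated projective modules. Type $\Fi$ is equivalent to type $\FPi$ together with finite presentability \cite[Chapter VIII]{Bro82}. Our general result is the following.

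\begin{thmintro}\label{thm-general}
Let $A$ be a finitely presented group with solvable word problem.
\begin{enumerate}[label=(\alph*)]
\item There is a group $G$ of type $\Fi$ with a normal subgroup $N\simeq\bigoplus_{\N}A$ such that $G/N$ has trivial amenable radical. It can be chosen to contain every finitely presented group.
\item For every countable group $\Gamma$, there is a group $G$ of type $\FPi$ that contains $\Gamma$ and has a normal subgroup $N$ with the same two properties.
\end{enumerate}
\end{thmintro}

No higher finiteness property is required of $A$.

\subsection*{A finitely presented simple group}

To apply Theorem \ref{thm-general} we need a finitely presented example to start with. The one we give is explicit, and its construction is independent of Theorem \ref{thm-general}.

\begin{thmintro}\label{thm-simple}
There is a finitely presented simple group that is neither amenable nor $C^\ast$-simple. It is an amalgamated product of two finitely generated amenable groups over a subgroup of index six in both.
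\end{thmintro}

The group is
\[
\big(W\wr\Alt(6)\big)\ast_{W\times W}\big(W\wr\Alt(6)\big),
\]
where $W$ is an amenable branch group isomorphic to $W\wr\Alt(5)$. The two embeddings of $W\times W$ differ by the exchange of the factors.

\subsection*{Groups of type $\Fi$}

Together, the two theorems give our main result. It strengthens both the existence statement and the countable embedding theorem of \cite{LB}.

\begin{thmintro}\label{thm-main}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item There is a group of type $\Fi$ that has trivial amenable radical, is not $C^\ast$-simple, and contains every finitely presented group.
\item Every countable group embeds into a group of type $\FPi$ that has trivial amenable radical and is not $C^\ast$-simple.
\end{enumerate}
\end{thmintro}

In particular, the reduced $C^\ast$-algebra of a group of type $\Fi$ can have a unique trace without being simple. By Higman's theorem \cite{Hig}, the finitely generated subgroups of the group in (a) are exactly the finitely generated recursively presented groups. So that group has as many finitely generated subgroups as a finitely presented group can have, and $\FPi$ cannot be replaced by $\Fi$ in (b).

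We do not obtain an example that is both simple and of type $\Fi$, since the groups of Theorem \ref{thm-main} map onto $\Z$. Our groups also have torsion, and we do not know whether there is an example with a finite classifying space.

\section{General result}\label{sec-general}

The group $G$ of Theorem \ref{thm-general} will be an ascending HNN-extension. In \S\ref{sub-negligible} we give a condition on an endomorphism that makes the extension of type $\FPi$. In \S\ref{sub-computable} we find endomorphisms of a large permutation group that satisfy this condition, and we lift them to finitely presented groups. In \S\ref{sub-tight} we show that finitely many further relations suffice to make $\bigoplus A$ normal.

\subsection{Negligible homomorphisms}\label{sub-negligible}

This paragraph reformulates ideas of \cite{OAI,BM}, which go back in part to \cite{BDH}. Proposition \ref{prop-torus} is a version of the ascending-torus theorem of \cite{OAI}. Lemma \ref{lem-linear} is a version of the lemma on idempotents in \cite{OAI}, where the primes $2$ and $3$ are combined as they are below. We give proofs because we need a more flexible form of these statements.

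If two homomorphisms $\alpha,\beta:E\to E'$ have commuting images, we write $\alpha\cdot\beta$ for their pointwise product. For $\cD\subset\Hom(E,E')$, let $M(\cD)$ be the abelian group with a generator $[\alpha]$ for each $\alpha\in\cD$, and the relation
\[
[\alpha\cdot\beta]=[\alpha]+[\beta]
\]
whenever $\alpha,\beta\in\cD$ have commuting images and $\alpha\cdot\beta\in\cD$. If $\cD$ is invariant under conjugation by $E'$, then $E'$ acts on $M(\cD)$, and the centralizer of $\alpha(E)$ fixes $[\alpha]$.

\begin{defi}
A homomorphism $\alpha:E\to E'$ is \emph{negligible} if $[\alpha]=0$ in $M(\Hom(E,E'))$, or equivalently in $M(\cD)$ for some finite $\cD$.
\end{defi}

Composing a negligible homomorphism on either side with any homomorphism gives a negligible one. The product of two negligible homomorphisms with commuting images is negligible.

\begin{prop}\label{prop-torus}
Let $\varphi$ be a negligible endomorphism of a finitely generated group $E$, with $\ker\varphi^2=\ker\varphi$. Then
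\[
G=\langle E,t\mid tut^{-1}=\varphi(u),\ u\in E\rangle
\]
is of type $\FPi$. If $E$ is finitely presented, then $G$ is of type $\Fi$.
\end{prop}

\begin{proof}
If $E$ is finitely presented then so is $G$, so it is enough to prove the first assertion. Replacing $E$ by $E/\ker\varphi$ does not change $G$. The induced endomorphism is injective, and its square is a composition
\[
E/\ker\varphi\to E\xrightarrow{\varphi}E\to E/\ker\varphi .
\]
So we may assume that $\varphi$ is injective and that $\nu=\varphi^2$ is negligible.

Fix a word metric on $E$. For $r\geq1$, let $R_r$ be the simplicial set whose $n$-simplices are the $(n+1)$-tuples of elements of $E$ of diameter at most $r$. It is connected, and $E$ acts freely on it with finitely many orbits in each dimension. The union of the $R_r$ is contractible. Call an endomorphism $\chi$ of $E$ \emph{$n$-null} if for every $r$ there is $s$ such that $\chi$ maps $R_r$ to $R_s$ and induces zero on $H_i$ for $1\leq i\leq n$. The identity is $0$-null.

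We claim that if $\chi$ is $(n-1)$-null, then $\nu\chi^2$ is $n$-null. Only degree $n$ needs an argument. Fix $r$, and choose $r',r''$ so that both maps $\chi:R_r\to R_{r'}$ and $\chi:R_{r'}\to R_{r''}$ vanish in degrees $1,\ldots,n-1$. Let $\Delta,i_1,i_2:R_r\to R_r\times R_r$ be the diagonal and the inclusions of the two factors through the vertex $1$. For $z\in H_n(R_r)$, the class
\[
z'=\Delta_\ast z-i_{1\ast}z-i_{2\ast}z
\]
is killed by both projections. By the K\"unneth formula, the classes killed by both projections form a natural extension of a sum of groups $\mathrm{Tor}(H_i,H_j)$ by a sum of groups $H_i\otimes H_j$, with $1\leq i,j\leq n-1$. The map $\chi\times\chi$ vanishes on both layers, so $\chi^2\times\chi^2$ sends $z'$ to zero in $H_n(R_{r''}\times R_{r''})$.

If $\alpha,\beta$ are endomorphisms with commuting images, the homomorphism $(u,v)\mapsto\alpha(u)\beta(v)$ maps $R_{r''}\times R_{r''}$ into some $R_s$. It follows that
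\[
((\alpha\cdot\beta)\chi^2)_\ast=(\alpha\chi^2)_\ast+(\beta\chi^2)_\ast
\]
as maps $H_n(R_r)\to H_n(R_s)$. Hence $\alpha\mapsto(\alpha\chi^2)_\ast$ defines a homomorphism from $M(\Hom(E,E))$ to $\varinjlim_s\Hom(H_n(R_r),H_n(R_s))$. It vanishes on $[\nu]=0$, which proves the claim. By induction, for every $n$ some power of $\varphi$ is $n$-null.

By the Bieri--Eckmann criterion \cite{BE}, the finitely generated group $G$ is of type $\FPi$ if $H_i(G,\Pi)=0$ for all $i\geq1$ and all products $\Pi=\prod_J\Z G$. The HNN-extension gives an exact sequence
\[
H_i(E,\Pi)\xrightarrow{1-\tau}H_i(E,\Pi)\to H_i(G,\Pi)\to H_{i-1}(E,\Pi)\xrightarrow{1-\tau}H_{i-1}(E,\Pi),
\]
where $\tau$ is induced on chains by $m\otimes c\mapsto mt^{-1}\otimes\varphi(c)$. The chain modules of $R_r$ are finitely generated and free over $\Z E$, and $\Z G$ is free over $\Z E$. Therefore
\[
H_i(E,\Pi)=\varinjlim_r\prod_J\big(\Z G\otimes_{\Z E}H_i(R_r)\big).
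\]
For $i\geq1$ this shows that $\tau$ is nilpotent, so $1-\tau$ is bijective. For $i=0$ the group is $\prod_J\Z[G/E]$. There $1-\tau$ is injective, because $\tau$ lowers by one the exponent sum in $t$ of every coset. Thus $H_i(G,\Pi)=0$ for $i\geq1$.
\end{proof}

Let $p$ be a prime, and let $V$ be an $\Fp[E]$-module with a given isomorphism $V\simeq V\oplus V$. For $1\leq i\leq4$, let $\alpha_i:E\to\mathrm{GL}(V^4)$ be the action on the $i$-th coordinate. Call a transformation of $V^4$ \emph{elementary} if it adds one summand to another in one of the two decompositions
\[
V^4=V\oplus V\oplus V\oplus V,\qquad V^4=(V\oplus V)\oplus V\oplus V\simeq V^3.
\]

\begin{lem}\label{lem-linear}
Let $E'$ be a group containing the subgroup of $\mathrm{GL}(V^4)$ generated by the $\alpha_i(E)$ and the elementary transformations. Assume that $\cD\subset\Hom(E,E')$ contains the $\alpha_i$, and is closed under conjugation and under products of homomorphisms with commuting images. Then $p[\alpha_1]=0$ in $M(\cD)$.
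\end{lem}

\begin{proof}
Take any three summands in one of the two decompositions. Let $\beta_1,\beta_2,\beta_3$ be the actions of $E$ on them, and let $e_{ij}$ add the $j$-th to the $i$-th. Since $e_{12}$ centralizes the image of $\beta_1\cdot\beta_2$, we have
\[
\delta:=e_{12}[\beta_1]-[\beta_1]=[\beta_2]-e_{12}[\beta_2].
\]
The element $e_{32}$ commutes with $e_{12}$ and with $\beta_1(E)$, so it fixes $\delta$. The element $e_{13}$ commutes with $e_{12}$ and with $\beta_2(E)$, so it fixes $\delta$ too. Hence $e_{12}=[e_{13},e_{32}]$ fixes $\delta$, and
\[
[\beta_1]=e_{12}^p[\beta_1]=[\beta_1]+p\delta .
\]
So $e_{12}$ fixes $p[\beta_1]$ and $p[\beta_2]$, and by symmetry so does $e_{21}$. As $e_{12}e_{21}^{-1}e_{12}$ conjugates $\beta_1$ to $\beta_2$, we get $p[\beta_1]=p[\beta_2]$.

The first decomposition now gives $p[\alpha_1]=p[\alpha_2]=p[\alpha_3]$, and the second gives $p[\alpha_1]+p[\alpha_2]=p[\alpha_3]$. The lemma follows.
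\end{proof}

The next statement is also contained in \cite{BM}, and in \cite{OAI} for finitely presented groups.

\begin{cor}\label{cor-envelope}
Every finitely generated group $E$ has an injective negligible homomorphism to a group $E^+$ obtained from a free product of finitely many copies of $E$ by adding finitely many relations.
\end{cor}

\begin{proof}
For $p=2,3$, take $V=\Fp[E\times\N]$. As an $E$-set, $V$ is the set of finitely supported functions from $E$ to a countably infinite pointed set. So the faithful action $\alpha_1$ on the set $V^4$ does not depend on $p$, up to isomorphism. By Lemma \ref{lem-linear}, the resulting homomorphism $\alpha:E\to\mathrm{Sym}(\N)$ satisfies $2[\alpha]=3[\alpha]=0$. Hence $[\alpha]=0$ in $M(\cD)$ for some finite $\cD$.

Take one copy of $E$ for each element of $\cD$. For each defining relation of $M(\cD)$, impose the corresponding commutation and product relations on the generators of these copies. This defines $E^+$. The map from $E$ onto the copy indexed by $\alpha$ is negligible, and it is injective because $\alpha$ factors through it.
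\end{proof}

\subsection{Computable permutations}\label{sub-computable}

From now until the end of the section, $A$ is a finitely presented group with solvable word problem. Let $S$ be an infinite computable set, to be chosen in \S\ref{sub-tight}, and let $X=S\times A$. We denote by $\cS$ the group of computable permutations of $X$ that commute with right multiplication by $A$. This group acts on $S=X/A$.

For $s\in S$ and $a\in A$, let $\lambda_s(a)\in\cS$ be left multiplication by $a$ on $\{s\}\times A$, extended by the identity. If $u\in\cS$ and $u(s,1)=(s',c)$, then
\begin{equation}\label{eq-lamp}
u\lambda_s(a)u^{-1}=\lambda_{s'}(cac^{-1}).
\end{equation}
So the groups $\lambda_s(A)$ generate a normal subgroup $\bigoplus_SA$ of $\cS$.

In this paragraph all isomorphisms of sets are computable. Let $\Omega$ be a right $A$-set isomorphic to $X$. An action of $\cS$ on $\Omega$ by computable permutations commuting with $A$ defines an endomorphism of $\cS$, up to conjugation.

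Let $\HF(X)$ be the set of hereditarily finite sets with atoms in $X$, the atoms included. The group $\cS$ acts on it. We call a computable $\cS$-set \emph{small} if it is isomorphic to a decidable invariant subset of $\HF(X)$. The set $X$ is small, and so is any computable set with trivial action. By the usual codings, smallness is preserved by finite products, finite disjoint unions, and the operations $Z\mapsto\Fp[Z]$ and $Z\mapsto\HF(Z)$.

Put $\cH=\HF(X)\times\N$. If $Z$ is small, then $\cH$ contains a decidable copy of $Z\times\N$, so that $Z\sqcup\cH\simeq\cH$. Consequently:
\begin{equation}\label{eq-absorb}
\text{a small $\cS$-set that contains a decidable copy of $\cH$ is isomorphic to $\cH$.}
\end{equation}
Let $\Theta$ be an endomorphism of $\cS$ defined by the action $u(h,a)=(uh,a)$ on $\cH\times A$. Let $\cD$ be the smallest set of endomorphisms of $\cS$ that contains $\Theta$ and obeys two rules:
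\begin{itemize}
\item a conjugate of an element of $\cD$ is in $\cD$;
\item if $\alpha,\beta$ have commuting images and two of $\alpha,\beta,\alpha\cdot\beta$ are in $\cD$, then so is the third.
\end{itemize}

\begin{lem}\label{lem-theta}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item $\Theta\circ\Theta$ is conjugate to $\Theta$.
\item $M(\cD)=0$.
\item Let $I$ be a computable set and $I'\subset I$ a decidable subset with infinite complement. Let $\theta_{I'}$ be the action of $\cS$ on $X\times I$ that is the natural one on $X\times\{i\}$ for $i\in I'$, and is trivial elsewhere. Then $\theta_{I'}\in\cD$.
\end{enumerate}
\end{lem}

\begin{proof}
(i). The endomorphism $\Theta\circ\Theta$ comes from the action on $Z\times A$, where $Z=\HF(\cH\times A)\times\N$ and $\cS$ acts trivially on both copies of $A$. By \eqref{eq-absorb} we have $Z\simeq\cH$.

(ii). The group $M(\cD)$ is generated by the classes of the conjugates of $\Theta$. For $p=2,3$ let $V=\Fp[\cH]$, which is isomorphic to $V\oplus V$ since $\cH\simeq\cH\sqcup\cH$. Identify $X$ with $V^4\times A$. The elementary transformations of $V^4$ then belong to $\cS$, and each $\alpha_i$ is conjugate to $\Theta$ by \eqref{eq-absorb}. Lemma \ref{lem-linear} gives $2[\Theta]=3[\Theta]=0$, so $[\Theta]=0$.

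(iii). Consider
\[
\Omega=(X\times X\times\N)\sqcup(\cH\times A)\sqcup(\cH\times A),
\]
where $A$ acts diagonally on $X\times X$. Let $\alpha$ be the action of $\cS$ on the first factor $X$ and on the first copy of $\cH$. Let $\beta$ be the action on the second factor $X$ and on the second copy of $\cH$. These actions commute. The bijection
\[
(x,(s,a),n)\mapsto((xa^{-1},s,n),a)
\]
identifies $X\times X\times\N$ with $Z\times A$, where $Z=X\times S\times\N$. Under this identification $\alpha$ acts only on the small set $Z$. So $\alpha$ is conjugate to $\Theta$ by \eqref{eq-absorb}. The same holds for $\beta$, and hence $\gamma=\alpha\cdot\beta\in\cD$.

The diagonal of $X\times X$ gives a decidable copy of $X\times\N$ in $\Omega$, on which $\gamma$ is the natural action. The elements of $\cH$ that involve no atoms give a second decidable copy of $X\times\N$, on which $\gamma$ is trivial. Therefore the actions $1\sqcup\gamma$ and $\theta_{I'}\sqcup\gamma$ on $(X\times I)\sqcup\Omega$ are both isomorphic to $\gamma$. By the second rule, $\theta_{I'}\sqcup1\in\cD$. This action is isomorphic to $\theta_{I'}$ because $I\setminus I'$ is infinite.
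\end{proof}

Statement (i) is what lets us pass to finitely presented groups: a finite set of relations becomes invariant under $\Theta$ after a single step.

\begin{lem}\label{lem-lift}
Let $\Sigma_0\subset\cS$ and $\cD_0\subset\cD$ be finite. There are a finitely generated free group $F$, a homomorphism $\pi:F\to\cS$ whose image contains $\Sigma_0$, and endomorphisms $\tilde\alpha$ of $F$ with $\pi\tilde\alpha=\alpha\pi$ for $\alpha\in\cD_0$, with the following property. Every finite subset $R$ of $\ker\pi$ lies in a normal subgroup $K\leq\ker\pi$ of $F$ such that $F/K$ is finitely presented, and every $\tilde\alpha$ preserves $K$ and induces a negligible endomorphism of $F/K$.
\end{lem}

\begin{proof}
By Lemma \ref{lem-theta}(ii), there is a finite $\cD_1\subset\cD$ containing $\cD_0$ such that the elements of $\cD_0$ vanish in $M(\cD_1)$. After enlarging $\cD_1$, we can list its elements, starting with $\Theta$, so that each is obtained from earlier ones by one of the two rules. Choose $c\in\cS$ with $\Theta^2(u)=c\Theta(u)c^{-1}$ for all $u$. Let $\Sigma$ be a finite set containing $\Sigma_0$, $c$, and the conjugating elements used in the list.

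Let $F$ be free on symbols $x_\sigma,x'_\sigma$ for $\sigma\in\Sigma$, and put
\[
\pi(x_\sigma)=\sigma,\qquad\pi(x'_\sigma)=\Theta(\sigma),\qquad
\tilde\Theta(x_\sigma)=x'_\sigma,\qquad\tilde\Theta(x'_\sigma)=x_cx'_\sigma x_c^{-1}.
\]
Then $\pi\tilde\Theta=\Theta\pi$. We lift the other elements of $\cD_1$ in order. The conjugate of $\alpha$ by $\sigma$ is lifted to the conjugate of $\tilde\alpha$ by $x_\sigma$. For the second rule, with $\gamma=\alpha\cdot\beta$, the missing lift is defined on each basis element $x$ by the equation $\tilde\gamma(x)=\tilde\alpha(x)\tilde\beta(x)$.

Enlarge $R$ so that it contains the finitely many relators
\[
\tilde\Theta^2(x)=x_c\tilde\Theta(x)x_c^{-1},\qquad[\tilde\alpha(x),\tilde\beta(y)]=1,\qquad\tilde\gamma(x)=\tilde\alpha(x)\tilde\beta(x).
\]
Here $x,y$ range over the basis, and $\gamma=\alpha\cdot\beta$ over the defining relations of $M(\cD_1)$. All these relators lie in $\ker\pi$. Let $K$ be the normal closure of $R\cup\tilde\Theta(R)$.

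Modulo $K$, the displayed identities hold for all $x,y\in F$. The first one gives $\tilde\Theta^2(R)\subset K$, so that $\tilde\Theta(K)\subset K$. Going through the list and using the third one, we see that every lift preserves $K$. The induced endomorphisms of $F/K$ satisfy the defining relations of $M(\cD_1)$, so those coming from $\cD_0$ are negligible.
\end{proof}

\subsection{Finitely generated stabilizers}\label{sub-tight}

As for permutational wreath products \cite{Cor}, the relations \eqref{eq-lamp} follow from finitely many of them when point stabilizers are finitely generated. We need this finite generation to hold in a finitely presented cover.

\begin{defi}
A subgroup $B\leq\cS$ is \emph{tight} if it is transitive on $S$, and is a quotient of a finitely presented group $\tilde B$ in which the stabilizer of a point of $S$ is finitely generated.
\end{defi}

\begin{lem}\label{lem-tight}
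Let $B$ be tight, and let $K\leq B$ be a finitely generated subgroup with finitely many orbits on $S$.
\begin{enumerate}[label=(\alph*)]
\item If $B'$ is tight and contains $K$, then $\langle B,B'\rangle$ is tight.
\item If $u\in\cS$ and $uKu^{-1}\leq B$, then $\langle B,u\rangle$ is tight.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $s_0\in S$ and a finite set $S_0$ meeting every $K$-orbit. For $s\in S$, choose $g_s\in\tilde B$ with $g_ss_0=s$.

(a). Choose $g'_s\in\tilde B'$ in the same way. Let $E$ be obtained from $\tilde B\ast\tilde B'$ by identifying, for each generator of $K$, a lift in $\tilde B$ with a lift in $\tilde B'$. This is a finitely presented cover of $\langle B,B'\rangle$. Let $C\leq E_{s_0}$ be generated by the images of $\tilde B_{s_0}$ and $\tilde B'_{s_0}$ and by the elements $g_s^{-1}g'_s$ with $s\in S_0$. The maps $s\mapsto g_sC$ and $s\mapsto g'_sC$ from $S$ to $E/C$ are equivariant under $\tilde B$ and $\tilde B'$ respectively. They agree on $S_0$, hence on $KS_0=S$. So they define an $E$-equivariant map sending $s_0$ to $C$. Thus $E_{s_0}=C$, which is finitely generated.

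(b). Let $E$ be obtained from $\tilde B\ast\langle\tilde u\rangle$ by imposing $\tilde u\tilde k\tilde u^{-1}=\tilde k'$ for each generator $k$ of $K$, where $\tilde k,\tilde k'\in\tilde B$ lift $k$ and $uku^{-1}$. Let $C\leq E_{s_0}$ be generated by the image of $\tilde B_{s_0}$ and by the elements $g_{us}^{-1}\tilde ug_s$ with $s\in S_0$. The map $\eta(s)=g_sC$ is $\tilde B$-equivariant. The set of $s$ with $\tilde u\eta(s)=\eta(us)$ contains $S_0$, and it is $K$-invariant by the imposed relations. So $\eta$ is $E$-equivariant, and again $E_{s_0}=C$.
\end{proof}

We now choose $S$. The aim is to describe every element of $\cS$ by means of a fixed finite set of permutations. By the Davis--Putnam--Robinson--Matiyasevich theorem \cite{Mat}, there are an integer $k$ and an integer polynomial $P$ such that every recursively enumerable subset of $\Z^6$ has the form
\[
\{x\in\Z^6\ :\ P(e,x,w)=0\text{ for some }w\in\Z^k\}
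\]
for some integer $e$. Fix a finitely generated free subgroup $\Phi\leq\mathrm{SL}(2,\Z)$ and a surjective homomorphism $b\mapsto\bar b$ from $\Phi$ to $A$. Put
\[
L=\Z^3\times\Z^k\times\Phi,\qquad D=L\times\Z,\qquad S=D\times\{0,1,2,3,4\}.
\]
We write the elements of the group $D$ as $(y,m,n,w,b,r)$, and we call $D\times\{j\}$ the $j$-th \emph{sheet}. Let $s_0=(d_0,0)$, where $d_0$ is the identity of $D$.

Separating the coordinate $y$ from the others gives $S=\Z\times I$, with $s_0=(0,i_0)$. Fix a computable bijection $S\to\Z$ sending $s_0$ to $0$. Through it we regard each $u\in\cS$ as a permutation of $\Z\times A$, and we identify $X=(\Z\times A)\times I$ with $X\times I$. We define two endomorphisms of $\cS$:
\begin{itemize}
\item $\theta(u)$ applies $u$ to the coordinates $(y,a)$ at all points of the sheet $0$, and is trivial elsewhere;
\item $f(u)$ applies $u$ to the coordinates $(y,a)$ on $\Z\times\{i_0\}$, and is trivial elsewhere.
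\end{itemize}
Both are in $\cD$ by Lemma \ref{lem-theta}(iii). The endomorphism $f$ is injective. It satisfies $f\lambda_s=\lambda_{\iota(s)}$, where $\iota:S\to S$ is an injection fixing $s_0$.

\begin{prop}\label{prop-tight}
There is a finite set $\Sigma_0\subset\cS$ such that, for every finite $\Sigma\subset\cS$, the group generated by $\Sigma_0$, $\theta(\Sigma)$ and $f(\Sigma)$ is tight and $2$-transitive on $S$.
\end{prop}

\begin{proof}
\emph{Step 1: a tight group $B_0$.} Let $\cP$ be the group of functions $L\to\Z$ given by integer polynomials of degree at most $2\deg P+2$ in $y,m,n,w$ and the entries of $b$. It is a finitely generated abelian group, invariant under left translation. The group $\cP\rtimes L$ acts on $D$, with $L$ acting by left translation and $Q\in\cP$ by $(\ell,r)\mapsto(\ell,r+Q(\ell))$. The action is transitive, and the stabilizer of $d_0$ is a subgroup of $\cP$. Letting $A$ act on itself on the left, we get an action on $X$ of
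\[
B_1=\big((\cP\rtimes L)\times A\big)\wr\Alt(5),
\]
in which $\Alt(5)$ permutes the sheets. This group is finitely presented and transitive on $S$, and the stabilizer of $s_0$ is finitely generated. So $B_1$ is tight.

Let $\mathrm{Hou}$ be the group of permutations of $\Z\times\{0,\ldots,4\}$ that are eventually translations on each of the ten half-lines. This is a Houghton group. It is finitely presented \cite{Bro87}, it is transitive, and its point stabilizers are isomorphic to itself. So $B_2=L\times\mathrm{Hou}$ is tight, where $\mathrm{Hou}$ acts on the coordinate $r$ and the sheet number. Both $B_1$ and $B_2$ contain the group $D$ of simultaneous left translations of the sheets, which has five orbits. By Lemma \ref{lem-tight}(a), $\langle B_1,B_2\rangle$ is tight.

Let $\kappa\in\cS$ be the identity off the sheet $0$, and be given over that sheet by
\[
\kappa(y,m,n,w,b,r;a)=(y+n-m,m,n,w,b,r;\bar ba).
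\]
It conjugates the group $D^5$ of independent left translations of the sheets into $B_1$. Indeed, on the sheet $0$ it normalizes the translations of the integer coordinates, and it conjugates $b\mapsto gb$ to $(b,a)\mapsto(gb,\bar ga)$. By Lemma \ref{lem-tight}(b), the group $B_0=\langle B_1,B_2,\kappa\rangle$ is tight. We take for $\Sigma_0$ a finite generating set of $B_0$.

\emph{Step 2: admissible sets.} For $Z\subset D$ and $\sigma\in\Alt(5)$, let $g_{Z,\sigma}$ permute the sheets by $\sigma$ at the points of $Z$, and be the identity elsewhere. Call $Z$ \emph{admissible} if $g_{Z,\sigma}\in B_0$ for all $\sigma$. The set $D$ is admissible, so complements of admissible sets are admissible. So are finite intersections, because
\[
[g_{Z,\sigma},g_{Z',\sigma'}]=g_{Z\cap Z',[\sigma,\sigma']}
\]
and $\Alt(5)$ is perfect. The set $\{r=0\}$ is admissible since $\mathrm{Hou}$ contains the finitary permutations. Conjugating by $Q\in\cP$ on all sheets shows that $\{r=Q\}$ is admissible. Hence $Z_Q=\{r=0,\ Q=0\}$ is admissible for every $Q\in\cP$.

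Taking for $Q$ a sum of squares, we find that $\{d_0\}$ is admissible, and so is the line $Y$ through $d_0$ in the direction of $y$. Let $K_0\simeq D^4$ be the group of independent translations of the sheets $1,\ldots,4$. The group $K_0$ and the elements $g_{D\setminus\{d_0\},\sigma}$ fix $s_0$, and together they act transitively on $S\setminus\{s_0\}$. So $B_0$ is $2$-transitive.

\emph{Step 3: adding $\theta(u)$ and $f(u)$.} Let $B$ be a tight group containing $B_0$, and let $u\in\cS$. It remains to show that $\langle B,\theta(u),f(u)\rangle$ is tight.

The triples $(m,n,b)\in\Z^2\times\Phi$ with $u(m,1)=(n,\bar b)$ form a recursively enumerable subset of $\Z^6$. Let $e$ be a parameter for this set, and put
\[
Q=(y-m)^2+P(e,m,n,b,w)^2\in\cP,\qquad Z=Z_Q.
\]
At a point of $Z$ we have $u(y,a)=(n,\bar ba)=(y+n-m,\bar ba)$. So $\theta(u)$ and $\kappa$ agree on $Z\times\{0,\ldots,4\}\times A$. This set contains the support of $g_{Z,\sigma}$, and therefore
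\[
\theta(u)\,g_{Z,\sigma}\,\theta(u)^{-1}=\kappa\,g_{Z,\sigma}\,\kappa^{-1}\in B_0.
\]
Moreover $\theta(u)$ commutes with $K_0$, and with the group $K_1$ of translations of the sheet $0$ that do not change $y$. Every value of $y$ occurs in $Z$, so every $K_1$-orbit in the sheet $0$ meets $Z\times\{0\}$. Hence $K_0$, $K_1$ and the $g_{Z,\sigma}$ generate a transitive group, and $\langle B,\theta(u)\rangle$ is tight by Lemma \ref{lem-tight}(b).

Finally, $f(u)$ agrees with $\theta(u)$ on $Y\times\{0,\ldots,4\}\times A$ and is trivial elsewhere. So it conjugates each $g_{Y,\sigma}$ as $\theta(u)$ does, and it commutes with $K_0$ and with each $g_{D\setminus Y,\sigma}$. The group generated by $K_0$, the $g_{Y,\sigma}$ and the $g_{D\setminus Y,\sigma}$ is transitive. A last application of Lemma \ref{lem-tight}(b) completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm-general}}

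We first combine the two previous paragraphs.

\begin{prop}\label{prop-cover}
There are a finitely presented group $U$, a negligible endomorphism $\tilde f$ of $U$, a homomorphism $\pi:U\to\cS$ with $\pi\tilde f=f\pi$, and a normal subgroup $\Lambda$ of $U$, such that $U/\Lambda$ is finitely presented and
\[
\tilde f(\Lambda)\subset\Lambda,\qquad\pi(\Lambda)=\bigoplus\nolimits_SA,\qquad\Lambda\cap\ker\tilde f=\Lambda\cap\ker\pi.
\]
\end{prop}

\begin{proof}
Write $\lambda=\lambda_{s_0}$, and let $\Sigma_0$ be as in Proposition \ref{prop-tight}. Apply Lemma \ref{lem-lift} to $\cD_0=\{\theta,f\}$ and to the union of $\Sigma_0$ with a finite generating set of $\lambda(A)$. Let $\Sigma$ be the image under $\pi$ of a basis of $F$, and put $B=\langle\Sigma_0,\theta(\Sigma),f(\Sigma)\rangle$. This group is tight and $2$-transitive. We have $f(\pi(F))\leq B\leq\pi(F)$, and $\lambda(A)\leq B$ because $f\lambda=\lambda$.

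Let $\tilde B\to B$ be a cover as in the definition of tightness. It remains such a cover if we add finitely many relations that hold in $B$. Since $A$ is finitely presented and $\tilde B_{s_0}$ is finitely generated, we may therefore assume that:
\begin{itemize}
\item $\lambda$ lifts to a homomorphism $\tilde\lambda:A\to\tilde B$;
\item $\tilde B_{s_0}$ normalizes $\tilde\lambda(A)$, as prescribed by \eqref{eq-lamp};
\item $\tilde\lambda(A)$ commutes with $g\tilde\lambda(A)g^{-1}$ for one element $g\in\tilde B$ that moves $s_0$.
\end{itemize}
The conjugates of $\tilde\lambda(A)$ are then indexed by $S$, and they commute pairwise by $2$-transitivity. So the normal subgroup $\tilde\Lambda$ of $\tilde B$ that they generate maps isomorphically onto $\bigoplus_SA$.

Now choose the finite set $R$ of Lemma \ref{lem-lift} so large that, for $U=F/K$, the following hold. The map $\tilde B\to\cS$ lifts to a homomorphism $\rho:\tilde B\to U$, we have $\tilde f(U)\leq\rho(\tilde B)$, and $\tilde f\rho\tilde\lambda=\rho\tilde\lambda$. Each of these conditions amounts to finitely many relations that hold in $\cS$.

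Let $\Lambda$ be the normal closure of $\rho\tilde\lambda(A)$ in $U$. Then $U/\Lambda$ is finitely presented, $\pi(\Lambda)=\bigoplus_SA$, and $\tilde f(\Lambda)\leq\rho(\tilde\Lambda)\leq\Lambda$. The map $\pi$ is injective on $\rho(\tilde\Lambda)$. So for $u\in\Lambda$ we have $\tilde f(u)=1$ if and only if $f(\pi(u))=1$, that is, if and only if $\pi(u)=1$.
\end{proof}

We have no control on the kernel of $\pi$. To exclude amenable normal subgroups, we add a universal group as a second factor.

\begin{proof}[Proof of Theorem \ref{thm-general}]
For (a), let $U'$ be a finitely presented group containing every finitely presented group \cite{Hig}. For (b), fix an oracle relative to which $\Gamma$ is recursively presented. Let $U'$ be a finitely generated group, recursively presented relative to this oracle, that contains every countable group with such a presentation. One obtains $U'$ by applying the embedding theorem of \cite{HNN} to the free product of all these presentations; see \cite{BM}.

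Take $U,\tilde f,\pi,\Lambda$ from Proposition \ref{prop-cover}, write $u\mapsto\bar u$ for the map $U\to U/\Lambda$, and put $E_0=(U/\Lambda)\times U'$. Apply Corollary \ref{cor-envelope} to $E_0\ast\Z$. In both cases the group $(E_0\ast\Z)^+$ embeds into $U'$, so we obtain an injective negligible homomorphism
\[
j:E_0\to E_0\ast\Z\to U'.
\]
It is not surjective. For $1\neq g\in E_0$, the normal closure of $g$ in $E_0\ast\Z$ contains a free product of three copies of $\langle g\rangle$. So the normal closure of $j(g)$ in $U'$ is not amenable.

Define an endomorphism of $E=U\times U'$ by
\[
\varphi(u,v)=\big(\tilde f(u),\,j(\bar u,v)\big).
\]
It is the product of two negligible homomorphisms with commuting images, so it is negligible. Since $j$ is injective,
\[
\ker\varphi=(\Lambda\cap\ker\tilde f)\times1=(\Lambda\cap\ker\pi)\times1 .
\]
If $\varphi(u,v)\in\ker\varphi$, then $j(\bar u,v)=1$ and $f(\pi(u))=1$, so $(u,v)\in\ker\varphi$. Hence Proposition \ref{prop-torus} applies. The resulting group $G$ is of type $\Fi$ in case (a), and of type $\FPi$ in case (b). It is an ascending HNN-extension of $E/\ker\varphi$, so it contains $U'$.

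Let $\Lambda'$ be the image of $\Lambda\times1$ in $E/\ker\varphi$. The map $\pi$ identifies $\Lambda'$ with $\bigoplus_SA$, and conjugation by $t$ with $f$. The increasing union
\[
N=\bigcup_{n\geq0}t^{-n}\Lambda't^n
\]
is the normal closure of $\Lambda'$ in $G$. Since $f\lambda_s=\lambda_{\iota(s)}$ with $\iota$ injective, $N$ is the direct sum of a countably infinite family of copies of $A$.

The quotient $G/N$ is the ascending HNN-extension of $E_0$ along the induced endomorphism $\bar\varphi$, which is injective because its second coordinate is $j$. Let $E_\infty=\bigcup_n t^{-n}E_0t^n$ be the kernel of the map $G/N\to\Z$. Every non-trivial element of $E_\infty$ is conjugate to $\bar\varphi(g)$ for some $1\neq g\in E_0$. The normal closure of $\bar\varphi(g)$ in $E_0$ maps onto that of $j(g)$ in $U'$, so it is not amenable.

An amenable normal subgroup of $G/N$ therefore meets $E_\infty$ trivially, and so centralizes it. If this subgroup were non-trivial, then after conjugating by a power of $t$ it would contain an element $t^ng$ with $n>0$ and $g\in E_0$. We would get $\bar\varphi^n(E_0)=t^ngE_0g^{-1}t^{-n}=E_0$, which is impossible since $j$ is not surjective. So $G/N$ has trivial amenable radical.
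\end{proof}

\section{A finitely presented simple group}\label{sec-simple}

We write $E\wr\Alt(d)=E^d\rtimes\Alt(d)$. Our starting point is a well-known variant of a construction of P.~M.~Neumann \cite{Neu}; see also \cite{Seg}.

Let $\hat W$ be the free product of two copies of $\Alt(5)$, whose elements are written $\sigma$ and $\hat\sigma$ respectively. Define $\psi:\hat W\to\hat W\wr\Alt(5)$ by
\[
\psi(\sigma)=\sigma,\qquad\psi(\hat\sigma)=(\hat\sigma,\sigma,1,1,1).
\]
Iterating $\psi$ gives an action of $\hat W$ on the rooted $5$-ary tree. Let $K$ be the kernel of this action, and put $W=\hat W/K$. We have $K=\psi^{-1}(K^5)$. Define an increasing sequence of normal subgroups of $\hat W$ by $K_0=1$ and $K_{n+1}=\psi^{-1}(K_n^5)$.

\begin{lem}\label{lem-W}
The group $W$ is perfect and amenable, $\psi$ induces an isomorphism $W\simeq W\wr\Alt(5)$, and $K=\bigcup_nK_n$.
\end{lem}

\begin{proof}
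The group $W$ is generated by two perfect subgroups. Each generator is a finite-state automorphism with at most two non-trivial sections at each level. So $W$ is generated by bounded automata, and such groups are amenable \cite{BKN}.

Choose $\tau\in\Alt(5)$ with $\tau(1)=1$ and $\tau(2)=3$. Then
\[
\psi([\hat\sigma_1,\tau\hat\sigma_2\tau^{-1}])=([\hat\sigma_1,\hat\sigma_2],1,1,1,1).
\]
As $\Alt(5)$ is perfect, the image of $\psi$ contains every $(\hat\sigma,1,1,1,1)$, and hence every $(1,\sigma,1,1,1)$. It also contains $\Alt(5)$, so $\psi$ is onto and induces the stated isomorphism.

Clearly $K_n\leq K$. Conversely let $w=\tau_0\hat\sigma_1\tau_1\cdots\hat\sigma_m\tau_m\in K$. We argue by induction on $m$. If $m\leq1$, the action on the first two levels shows that $w=1$. If $m\geq2$, write $\psi(w)=(w_1,\ldots,w_5)\in K^5$. Each $w_i$ is a product $x_1\cdots x_m$ with $x_j\in\{\hat\sigma_j,\sigma_j,1\}$. The product $x_1x_2$ can be written with at most one hatted letter, so $w_i$ can be written with at most $m-1$. By induction all the $w_i$ lie in some $K_n$, and then $w\in K_{n+1}$.
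\end{proof}

Let $\Alt(6)$ act on $\{0,\ldots,5\}$. In $W\wr\Alt(6)$, the stabilizer of $0$ is
\[
W\times(W\wr\Alt(5))\simeq W\times W,
\]
where the first factor is the coordinate $0$ and the isomorphism comes from $\psi$. We take two copies $G_1,G_2$ of $W\wr\Alt(6)$, and we form
\[
G=G_1\ast_{W\times W}G_2
\]
by identifying $(w,w')\in G_1$ with $(w',w)\in G_2$.

\subsection{Proof of Theorem \ref{thm-simple}}

The group $W$ is not assumed to be finitely presented. Instead, its relations become redundant in $G$, much as in the Thompson-like groups of \cite{Rov,Nek}.

\begin{prop}\label{prop-fp}
The group $G$ is finitely presented.
\end{prop}

\begin{proof}
Let $\hat G_1,\hat G_2$ be two copies of the finitely presented group $\hat W\wr\Alt(6)$. Define $\iota_i:\hat W\times\hat W\to\hat G_i$ by
\[
\iota_i(w,w')=(w,\psi(w'))\in\hat W\times(\hat W\wr\Alt(5)).
\]
Let $\hat G$ be the quotient of $\hat G_1\ast\hat G_2$ by the relations $\iota_1(w,w')=\iota_2(w',w)$. It suffices to impose them on generators of $\hat W\times\hat W$, so $\hat G$ is finitely presented. The group $G$ is obtained from $\hat G$ by killing $K^6$ in both $\hat G_1$ and $\hat G_2$.

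We show by induction that both copies of $K_n^6$ are already trivial in $\hat G$. This is clear for $n=0$. Assume it for $n$, and let $w\in K_{n+1}$. In $\hat G$ we have
\[
\iota_1(w,1)=\iota_2(1,w)=(1,\psi(w)),
\]
and the right-hand side lies in the subgroup $K_n^6$ of $\hat G_2$. So $K_{n+1}$ is trivial in the coordinate $0$ of $\hat G_1$, and by conjugation in all coordinates. The same holds for $\hat G_2$. By Lemma \ref{lem-W} we conclude that $\hat G=G$.
\end{proof}

Let $T$ be the Bass--Serre tree of $G$. It is regular of degree six. For an oriented edge $e$, let $\bar e$ be the opposite edge, and let $T_e$ be the half-tree into which $e$ points. The stabilizer of the origin of $e$ is a copy of $W\wr\Alt(6)$ whose six coordinates correspond to the edges leaving this vertex. We denote by $W_e\simeq W$ the coordinate corresponding to $e$. By the definition of the amalgam,
\begin{equation}\label{eq-edge}
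G_e=W_e\times W_{\bar e},\qquad W_e=\Big(\prod_{e'}W_{e'}\Big)\rtimes\Alt(5).
\end{equation}
Here $e'$ ranges over the five edges that follow $e$ without backtracking, the group $\Alt(5)$ permutes these edges, and the second equality is given by $\psi$.

\begin{lem}\label{lem-halftree}
The group $W_e$ fixes $T_{\bar e}$ pointwise and acts faithfully on $T_e$. In particular $G$ acts faithfully on $T$.
\end{lem}

\begin{proof}
Every edge of $T_{\bar e}$, suitably oriented, is the first edge $e_0$ of a non-backtracking path that ends with $e$. By \eqref{eq-edge} we have $W_e\leq W_{e_0}\leq G_{e_0}$, which proves the first assertion. It then follows from \eqref{eq-edge}, level by level, that $W_e$ acts on $T_e$ as $W$ acts on the rooted $5$-ary tree, hence faithfully. So $G_e=W_e\times W_{\bar e}$ acts faithfully on $T$, and it contains the kernel of the action of $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-simple}]
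The group $G$ is finitely presented by Proposition \ref{prop-fp}, and $G_1,G_2$ are finitely generated and amenable by Lemma \ref{lem-W}.

For simplicity we use the standard commutator argument, as in \cite{Tits}. Let $N$ be a normal subgroup of $G$, and let $1\neq g\in N$. By Lemma \ref{lem-halftree} the element $g$ moves some end of $T$, so there is an edge $e$ with $gT_e\cap T_e=\emptyset$. Then $gW_eg^{-1}$ commutes with $W_e$, and
\[
[a,b]=[[a,g],b]\in N\qquad\text{for all }a,b\in W_e .
\]
As $W$ is perfect, $W_e\leq N$. By \eqref{eq-edge}, $N$ also contains $W_{e'}$ for an edge $e'$ following $e$, and $e,e'$ represent the two orbits of oriented edges. So $N$ contains all edge stabilizers. These generate the vertex stabilizers, and therefore $N=G$.

Theorem A of \cite{LB} states that a countable group of automorphisms of a tree is not $C^\ast$-simple if its action is minimal and of general type, fixators of half-trees are non-trivial, and the stabilizer of some end is amenable. The action of $G$ on $T$ is minimal and of general type, because the edge group has index six in both vertex groups. In particular $G$ contains non-abelian free subgroups and is not amenable. Fixators of half-trees are non-trivial by Lemma \ref{lem-halftree}. The stabilizer of an end maps to $\Z$, with kernel an increasing union of subgroups of edge stabilizers, so it is amenable. Hence $G$ is not $C^\ast$-simple.
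\end{proof}

\subsection{Embedding theorem}

We conclude with the proof of Theorem \ref{thm-main}. Let $A$ be the group of Theorem \ref{thm-simple}. Being finitely presented and simple, it has solvable word problem \cite[Chapter IV]{LS}. Let $G$ and $N\simeq\bigoplus_\N A$ be given by part (a) or part (b) of Theorem \ref{thm-general}. The group $G$ has the required finiteness property and the required subgroups.

The amenable radical of $G$ has trivial image in $G/N$, so it lies in $N$. A non-trivial normal subgroup of $N$ contains one of the simple non-amenable factors. So the amenable radical of $G$ is trivial.

Finally, every normal subgroup of a $C^\ast$-simple group is $C^\ast$-simple \cite[Theorem 1.4]{BKKO}. Since $A\triangleleft N\triangleleft G$ and $A$ is not $C^\ast$-simple, the group $G$ is not $C^\ast$-simple. \qed

\end{document}
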